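\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\bS}{\mathbb S}\newcommand{\A}{\mathcal A}\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}\newcommand{\ve}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\ind}{\operatorname{ind}}

\title[Interacting superconductors in three dimensions]{Interacting Topological Superconductors in Three Dimensions: The Strong Index Survives Modulo Sixteen}
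\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study gapped fermions on $\ZZ^3$ with a time-reversal symmetry whose square is the fermion parity (class DIII), allowing disorder and interactions of any strength. We prove that two free-fermion ground states in the same interacting phase have strong indices which agree modulo $16$. This is the stability half of the $\ZZ_{16}$ classification predicted by Kitaev. It also gives the predicted moduli $8$ and $4$ in classes AIII and CI, and so covers all three integer entries of the periodic table in dimension three.

No field-theoretic description is assumed. The proof rests on a many-body form of spherical locality, under which canonical purification is a local operation. This turns time reversal into a unitary symmetry of a two-dimensional state, whose defects can be analyzed without knowing the classification of two-dimensional phases.
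\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The periodic table \cite{SRFL08,Kit09} assigns a group of topological phases to each dimension and each Altland--Zirnbauer class. For non-interacting fermions it is a theorem about paths. Chung and Shapiro \cite{CS26} showed that the strong index labels exactly the path-components of the spherically-local, bulk-non-trivial gapped Hamiltonians. An interacting path, however, may join two Hamiltonians which no quadratic path joins. The first example, eight Majorana chains, was found by Fidkowski and Kitaev \cite{FK10}. One must therefore ask how much of each entry of the table remains.

The best-known case of this question is class DIII in three dimensions, the class of superfluid $^3$He-B. Its free index $\nu$ is an integer, and it is predicted that exactly $\nu$ modulo $16$ survives \cite{Kit15,FCV13,WS14,MFCV14}. The prediction has two halves. The first says that sixteen copies can be disentangled, and asks for one path. The second says that fewer copies cannot, and asks us to exclude every interacting path. We prove the second half, for infinite lattice systems.

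The difficulty is that an interacting path can leave an arbitrary two-dimensional invertible state on a surface. Such states have not been classified, and an unknown one might undo the bulk index. Chung and Shapiro suggested that spherical locality is the part of their work which should carry over to interacting systems. It does so here: a many-body version of it gives enough control of all invertible states at once.

\subsection{Existing literature}

The physical derivations are of two kinds. One analyzes vortices and anyons on the surface \cite{FCV13,WS14,MFCV14}. The other assumes that a phase is described by an invertible field theory, and evaluates its partition function on $\RR P^4$ \cite{KTTW15,Wit16,FH21}; see \cite{DKS26} for a recent account. Neither proves a statement about general lattice Hamiltonians. Spectra of invertible lattice phases are constructed in \cite{Kub25,JST26}. We do not use them.

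Rigorous many-body indices for fermions are known in dimension one \cite{BO21,MS26} and in dimension two \cite{Og22,BBR24,So24}. The work closest to ours is Sopenko's. In \cite{So24} he used permutation defects to show that two-dimensional free fermions remain non-trivial when their Chern number is not divisible by $48$. In \cite{So25} he developed reflection positivity for two-dimensional invertible phases. Permutation defects and reflection positivity are also our main tools. We know of no earlier proof of the three-dimensional statement.

Several other ingredients come from earlier work.
\begin{itemize}[leftmargin=2em]
\item Trading time reversal for a unitary $\ZZ_2$ symmetry in one dimension lower is the domain-wall argument of \cite{HKT20,COSY20}. A crystalline version appears in \cite{SHFH17}.
\item That the surface can be a flat Chern band with particle-hole symmetry is known from \cite{WS16,ABD24}.
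\item Our invariant $\kappa$ is a graded form of Connes' obstruction \cite{Con77}, used much as in \cite{EN14,So21,Og22}. Our invariant $\theta$ is the statistics of a vortex, from Kitaev's sixteenfold way \cite{Kit06}.
\item Reflecting an interval by means of the standard form is familiar from conformal nets \cite{BDH15}. Factorizing evolutions over cones goes back to \cite{NO22}.
\end{itemize}

We now give the setting. For a real Hilbert space $V$, let $\A(V)$ be the $C^*$-algebra generated by self-adjoint elements $\gamma(v)$, linear in $v\in V$, with $\gamma(v)^2=\|v\|^2$. It is graded by the fermion parity $F\gamma(v)=-\gamma(v)$. A \emph{system} is a space $V=\bigoplus_{x\in\ZZ^3}V_x$ whose fibers have bounded even dimension, possibly zero. We write $\A=\A(V)$, and $\A_Z$ for the algebra of a set of sites $Z$. To \emph{stack} two systems is to take the direct sum of the fibers, and the graded tensor product of the states.

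A \emph{time reversal} is an on-site orthogonal operator $t$ with $t^2=-1$. It defines an antilinear automorphism $T\gamma(v)=\gamma(tv)$, with $T^2=F$. A state $\psi$ is $T$-invariant if $\psi(Ta)=\overline{\psi(a)}$ for all $a$.

\begin{defn}[interacting phase]\label{def:phase}
An \emph{interaction} is a family of even anti-self-adjoint elements $\Phi_Z(s)\in\A_Z$, indexed by finite sets $Z$ and piecewise continuous in $s\in[0,1]$, such that
\begin{equation}\label{eq:decay}
\sup_{x}\sum_{Z\ni x}(1+\diam Z)^k\sup_s\|\Phi_Z(s)\|<\infty\qquad(k\in\mathbb N).
\end{equation}
The time-one flow of the derivation $\sum_Z[\Phi_Z(s),\,\cdot\,]$ is called an \emph{evolution}. It is \emph{symmetric} if $T\Phi_Z(s)=\Phi_Z(s)$ for all $Z$ and $s$.

Two $T$-invariant pure states are in the same \emph{phase}, written $\psi\sim\psi'$, if
\[
(\psi\otimes\omega)\circ\alpha=\psi'\otimes\omega'
\]
for a symmetric evolution $\alpha$ and $T$-invariant pure product states $\omega,\omega'$. The two stacked systems are identified site by site, compatibly with $t$.
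\end{defn}

This is the usual equivalence relation, and it respects stacking. Smooth, uniformly gapped paths of symmetric local Hamiltonians give rise to symmetric evolutions \cite{BMNS12,NSY18}. Neither smallness nor translation invariance is required of $\Phi$.

A \emph{free Hamiltonian of class DIII} is $H=iA$, where $A$ is a real antisymmetric invertible operator on $\ell^2(\ZZ^3;\RR^N)$ with exponentially decaying matrix elements and $tA=-At$. Here $4\mid N$, and $t$ is the same at every site. The ground state $\psi_H$ is the quasi-free state with complex structure $\J=A|A|^{-1}$, that is,
\[
\psi_H(\gamma(v)\gamma(w))=\langle v,w\rangle+i\langle\J v,w\rangle .
\]
On the complexified space, $it$ is a chiral symmetry of $H$. The \emph{strong index} $\nu(H)\in\ZZ$ is the associated Fredholm index \cite{PSB16,CS26}. For periodic $H$ it is the three-dimensional winding number, equal to $\pm1$ for the lattice model of $^3$He-B.

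\begin{thm}[the strong index survives modulo sixteen]\label{thm:main}
Let $H,H'$ be free Hamiltonians of class DIII on $\ZZ^3$, possibly disordered. If $\psi_H\sim\psi_{H'}$, then $\nu(H)\equiv\nu(H')\pmod{16}$.
\end{thm}

Classes AIII and CI have larger symmetry groups which contain such a $T$. Their phases are defined by requiring all data in Definition~\ref{def:phase} to respect the larger group. Normalize their free indices so that the generator has index one.

\begin{cor}\label{cor:main}
In three dimensions, the free index is an invariant of the interacting phase modulo $8$ in class AIII, and modulo $4$ in class CI.
\end{cor}

\begin{table}[h]
\begin{tabular}{c|c|c|c}
Class & Free index & Index as a DIII system & Stable modulo\\\hline
DIII & $n\in\ZZ$ & $n$ & $16$\\
AIII & $n\in\ZZ$ & $2n$ & $8$\\
CI & $n\in\ZZ$ & $4n$ & $4$
\end{tabular}
\medskip
\caption{The integer entries of the periodic table in dimension three.}
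\end{table}

The arguments of \cite{FCV13,WS14,MFCV14} indicate that these moduli cannot be increased. We do not prove that, nor do we claim that every interacting phase contains a free state.

The proof runs as follows. By $K$-theory it suffices to treat one model with $\nu=\pm2n$, whose surface is a flat band of zero modes with Chern number $\pm n$. A symmetric disentangler would produce a slab with this band on its lower face, and a symmetric pure state $m$ on all other modes. Leaving the band empty gives an invertible two-dimensional state $\phi$. Putting the band at infinite temperature gives a $T$-invariant mixed state $\rho$.

The canonical purification of $\rho$ consists of two copies of $\phi$ and a filled Chern band, and $T$ makes it symmetric under the flip of the two copies. Because purification is local, this state can be terminated, so all of its defect invariants are trivial. A second purification shows that the flip defect of $\phi\otimes\phi$ and the vortex of $\phi$ carry the same obstruction. These two facts force $8\mid n$.

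Section~\ref{sec:loc} introduces the many-body notion of locality, and Section~\ref{sec:refl} the purification. Section~\ref{sec:surf} proves the two-dimensional obstruction, and Section~\ref{sec:3d} deduces Theorem~\ref{thm:main}. The standard facts (A1)--(A4) which we quote are stated in Appendix~\ref{app}.

\section{Locality}\label{sec:loc}

From now on tensor products are graded and automorphisms are even. States are even and \emph{primary}: the von Neumann algebra generated in the GNS representation is a graded factor, meaning that its even centre is $\CC$. Pure even states and the trace $\tr$ are primary, and primarity passes to stacks and restrictions. We write $\rho\approx\rho'$ for quasi-equivalence, which is also preserved by stacking and restriction. The antilinear automorphism fixing every $\gamma(v)$ is written $a\mapsto\bar a$, and $\bar\rho(a):=\overline{\rho(\bar a)}$.

For a homogeneous unitary $u$ of degree $|u|$ we put
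\[
\ad_u(a):=(-1)^{|u||a|}uau^* .
\]
A graded factor has trivial graded centre, since an odd $a$ with $aa^*=-a^*a$ vanishes. Hence $\ad_u$ determines $u$ up to a phase.

\subsection{Spherically-local states}

We look at a system from above. The \emph{direction} of a site $x$ is $(x_1,x_2)/\|(x_1,x_2)\|\in\bS^1$, and is $(1,0)$ on the third axis. For $X\subset\bS^1$, let $\A_X$ be the algebra of the sites with direction in $X$. Given a state, let $M_X$ be the weak closure of $\A_X$ in its GNS representation. We regard $\rho|_X$ as a state of the system from which all other sites have been removed.

Arcs are never dense in $\bS^1$, and ``left to right'' means counterclockwise. An automorphism is \emph{supported in $X$} if it has the form $\beta_X\otimes\id$. Two states \emph{agree on $X$} if their restrictions to $\A_X$ are quasi-equivalent.

One-body spherical locality asks that cones in disjoint directions be coupled compactly. The following is its many-body counterpart.

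\begin{defn}[split, regular, invertible]
A state $\rho$ is \emph{split} if it has the following property. For any points $q_1,\dots,q_r$ in cyclic order, $r\ge2$, and any disjoint open arcs $O_j\ni q_j$, there is $\beta=\beta_1\cdots\beta_r$, with $\beta_j$ supported in $O_j$, such that
\[
\rho\circ\beta\approx\bigotimes_j(\rho\circ\beta)|_{[q_j,q_{j+1})}.
\]
We say that $\beta$ \emph{cuts} $\rho$ at the $q_j$. A state $\rho$ is \emph{regular} if $\rho\otimes\rho'$ is split for some $\rho'$. It is \emph{invertible} if moreover $\rho$ and $\rho'$ are pure, and then $\rho'$ is called an \emph{inverse}.
\end{defn}

Product states are split. Stacks and conjugates of split states are split. The restriction of a split state to two disjoint closed arcs is quasi-equivalent to a product, as one sees by cutting in the two gaps. When $\rho$ is split and pure, the pieces $(\rho\circ\beta)|_{[q_j,q_{j+1})}$ are of type I, by (A2).

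\begin{lem}\label{lem:restrict}
If $\rho$ is split, or regular, then so is $\rho|_K$ for every arc $K=[b,c)$.
\end{lem}
\begin{proof}
It suffices to treat split states. Cut $\rho$ at those of the given points which are interior to $K$, with supports inside $K$. Cut it also at two points outside $\overline K$, with supports disjoint from $K$. Restricting to $K$ gives a product over the pieces of $K$. The remaining points need no cutting.
\end{proof}

An interaction is \emph{concentrated near} $Y\subset\RR^3$ if \eqref{eq:decay} holds with $\diam Z+\dist(x,Y)$ in place of $\diam Z$. An evolution is \emph{planar} if its interaction is concentrated near the plane $x_3=0$.

\begin{lem}\label{lem:planar}
Let $\beta$ be a planar evolution.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rho$ is split, regular or invertible, then so is $\rho\circ\beta$.
\item There is a planar evolution $\beta'$, generated by some of the terms which generate $\beta$, such that $\rho\circ\beta'$ agrees with $\rho$ on one open arc and with $\rho\circ\beta$ on another.
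\end{enumerate}
\end{lem}
\begin{proof}
Given $q_j\in O_j$, choose closed arcs $O_j'\subset O_j$ with $q_j$ in their interiors. Let $X_j$ be the arcs complementary to the $O_j'$. Let $\beta_{\rm out}$ be generated by the terms whose support lies over a single $X_j$. Let $Y$ be the union of the closed cones over the $O'_j$ in the plane $x_3=0$.

Every omitted term $\Phi_Z$ satisfies $\dist(x,Y)\le\diam Z+|x_3|$ for $x\in Z$. By (A1), $\beta_{\rm out}^{-1}\beta$ is therefore generated by an interaction concentrated near $Y$. If $Z\ni x$ does not lie over a single $O_j$, then $\diam Z+\dist(x,Y)\ge c\|x\|$ for a constant $c>0$. So the terms of this kind have summable norms. Deleting them and using (A1) again, we get
\begin{equation}\label{eq:factor}
\beta=\ad_u\circ\beta_{\rm out}\circ\beta_O .
\end{equation}
Here $u\in\A$ is an even unitary, and $\beta_O$ is a product of automorphisms supported in the $O_j$.

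Let $\rho$ be split, and let $\delta$ cut it at the $q_j$ with supports in the $O'_j$. Then $\delta$ commutes with $\beta_{\rm out}$, so
\[
\rho\circ\beta\circ(\beta_O^{-1}\delta)\approx(\rho\circ\delta)\circ\beta_{\rm out}.
\]
The right side is quasi-equivalent to a product over the arcs $[q_j,q_{j+1})$. This proves (a) for split states, and the other two cases follow by stacking.

For (b), take two small arcs $O_1,O_2$, and let $\beta'$ be the factor of $\beta_{\rm out}$ supported in $X_1$. Then $\rho\circ\beta'$ agrees with $\rho$ off $X_1$. By \eqref{eq:factor} it agrees with $\rho\circ\beta$ on $X_1\setminus(O_1\cup O_2)$.
\end{proof}

\begin{example}[quasi-free states]\label{ex:free}
Let $\J_s$ be a piecewise smooth path of complex structures such that $\J_s$ and $\dot\J_s$ are uniformly exponentially local. The real antisymmetric operator $G_s=\frac12\J_s\dot\J_s$ satisfies $\dot\J_s=[G_s,\J_s]$. Its second quantization generates an evolution relating the quasi-free states at the two ends. This evolution is planar if $G_s$ acts on finitely many horizontal layers. It is symmetric if every $\J_s$ anticommutes with $t$.

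Two anticommuting complex structures are joined by the path $\cos s\,\J_0+\sin s\,\J_1$. In particular $\J\oplus(-\J)$ is joined to the on-site complex structure $(v,w)\mapsto(-w,v)$. Hence every exponentially local quasi-free pure state on a single layer is invertible.
\end{example}

\subsection{Gluing and duality}

\begin{lem}[gluing]\label{lem:glue}
Let $\phi$ be invertible, and let $K$ be a closed arc or the whole circle. Let $\eta$ be a state defined on a neighborhood of $K$ which agrees with $\phi$ near every point of $K$. Then $\eta$ agrees with $\phi$ on $K$.
\end{lem}
\begin{proof}
Stack both states with an inverse of $\phi$, so that we may assume $\phi$ split. Choose cut points so densely, and the $O_j$ so small, that the two states agree on each $O_j\cup I_j\cup O_{j+1}$, where $I_j=[q_j,q_{j+1})$. If $K$ is an arc, place the first and last points just outside $K$, with their $O_j$ disjoint from $K$, and use only the $I_j$ between them.

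Let $\beta$ cut $\phi$. Then $\eta\circ\beta$ and $\phi\circ\beta$ agree on each $I_j$, and are of type I there. By (A2) they agree on $I=\bigcup_jI_j$. Finally $\beta^{-1}(\A_K)\subset\A_I$.
\end{proof}

\begin{lem}[local implementers]\label{lem:impl}
Let $\phi$ be invertible, and let $\delta$ be supported in a closed arc $X$. Suppose $\phi\circ\delta$ agrees with $\phi$ on a neighborhood of $X$. Then $\delta=\ad_u$ in the GNS representation of $\phi$, for a homogeneous unitary $u$ which lies in $M_O$ for every open arc $O\supset X$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:glue}, the pure states $\phi\circ\delta$ and $\phi$ are equivalent. So a unitary $u_0$ implements $\delta$, and it is homogeneous by irreducibility. With $\Gamma$ the grading operator, put $u=u_0\Gamma^{|u_0|}$. Then $\delta=\ad_u$, and $u$ graded-commutes with $\A_{X^c}$.

Suppose first that $\phi$ is split. Cut it at one point on each side of $X$, with supports in $O\setminus X$, and let $I\supset X$ be the arc between these points. By (A2), the weak closures of $\beta(\A_I)$ and $\beta(\A_{I^c})$ are each other's graded commutants. Since $\beta(\A_{I^c})\subset\A_{X^c}$ and $\beta(\A_I)\subset\A_O$, we get $u\in M_O$.

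In general, apply this to $u\otimes1$ and $\phi\otimes\phi'$, with $\phi'$ an inverse. Then take the partial expectation in $\phi'$.
\end{proof}

\section{The reflected state}\label{sec:refl}

Let $\rho$ be a state of $\A=\A(V)$, with von Neumann algebra $M$. Let $L^2(M)$ be the standard form \cite{Haa75}, with modular conjugation $J$. Let $\xi$ be the vector of the positive cone which represents $\rho$, and let $\Gamma$ be the canonical implementer of $F$. Let $\mathsf Z$ be $1$ on even vectors and $i$ on odd ones, and put $\Theta:=\mathsf ZJ$. Then $\Theta$ is an even antiunitary, and
\[
\Theta^2=1,\qquad\Theta\xi=\xi,\qquad\Theta M\Theta=\text{the graded commutant of }M .
\]
Hence
\[
a\otimes1\mapsto a,\qquad 1\otimes\bar a\mapsto\Theta a\Theta
\]
defines a representation of $\A\otimes\A=\A(V\oplus V)$. It is irreducible, because $M$ has trivial graded centre.

\begin{defn}[reflected state]
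The \emph{reflected state} $D(\rho)$ is the vector state of $\xi$ in this representation. The second copy of each mode is placed on the same site as the first.
\end{defn}

This is the graded canonical purification. The operator $\Theta$ implements the \emph{antilinear swap} $a\otimes1\leftrightarrow1\otimes\bar a$.

If $\zeta$ is a state on two copies of a system, $\zeta[j,k]$ denotes the same state carried by copies number $j$ and $k$. A minus sign on a label means that the generators of that copy are multiplied by $-1$.

\begin{lem}\label{lem:D}
The state $D(\rho)$ is pure, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Its marginals are $\rho$ and $\bar\rho$. If $\rho$ is pure, then $D(\rho)=\rho\otimes\bar\rho$.
\item If $\rho\approx\rho'$, then $D(\rho)\approx D(\rho')$. Also $D(\rho\circ\beta)=D(\rho)\circ(\beta\otimes\bar\beta)$, where $\bar\beta(a):=\overline{\beta(\bar a)}$.
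\item $D(\rho_1\otimes\rho_2)=D(\rho_1)\otimes D(\rho_2)$.
\item $\overline{D(\rho)}[j,k]=D(\rho)[k,j]$ and $D(\bar\rho)[j,k]=D(\rho)[-k,j]$.
\item $D(\tr)$ is quasi-free, with complex structure $(v,w)\mapsto(-w,v)$.
\item If $\rho$ is $T$-invariant, then $D(\rho)$ is invariant under the automorphism $S_T$ induced by the on-site involution $(v,w)\mapsto(-tw,tv)$.
\end{enumerate}
\end{lem}
\begin{proof}
Purity, (a) and (b) follow from the construction and the uniqueness of the standard form.

For (c), let $\Sigma$ be $-1$ on products of two odd vectors and $+1$ on the other homogeneous products. Computing the Tomita operator of a faithful even product state gives $J=\Sigma(J_1\otimes J_2)$. Also $\mathsf Z=\Sigma(\mathsf Z_1\otimes\mathsf Z_2)$. Hence $\Theta=\Theta_1\otimes\Theta_2$. The positive cone contains the product of two even positive vectors, so $\xi=\xi_1\otimes\xi_2$.

The first identity in (d) expresses $\Theta\xi=\xi$. For the second, $a\mapsto\bar a$ induces an antiunitary between the standard forms of $\rho$ and $\bar\rho$. It intertwines the operators $J$ and $\Gamma$, and sends $\mathsf Z$ to $\mathsf Z^*=\Gamma\mathsf Z$. It therefore fixes the generators of the first copy and negates those of the second. Thus $D(\bar\rho)[j,k]=\overline{D(\rho)}[j,-k]$, and the first identity applies.

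For (e), note that $\Theta\gamma(w)\Theta=iR_w\Gamma$, where $R_w$ is right multiplication by $\gamma(w)$. So the expectation of $\gamma(v)\otimes\gamma(w)$ is $i\langle v,w\rangle$. This determines the state.

For (f), $T$-invariance says that $\bar\rho$ is $\rho$ composed with the linear automorphism induced by $t$. By (b), $D(\bar\rho)$ is then $D(\rho)$ transformed by $t\oplus t$. By (d), it is also $D(\rho)$ transformed by $(v,w)\mapsto(-w,v)$. Comparing the two, and using that $D(\rho)$ is even, gives the invariance. The map is an involution because $t^2=-1$.
\end{proof}

\begin{lem}[reflection is local]\label{lem:Dlocal}
If $\rho$ is regular, then $D(\rho)$ is invertible. If two regular states agree near a point of $\bS^1$, then so do their reflected states.
\end{lem}
\begin{proof}
If $\beta$ cuts $\rho$, then $\beta\otimes\bar\beta$ cuts $D(\rho)$, by Lemma~\ref{lem:D}(b,c). So $D$ takes split states to split pure states. The first claim follows from (c).

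Suppose the two states agree on an arc $K$ with the given point in its interior. Their restrictions to $K$ have equivalent reflected states. So it suffices to show that $D(\rho)$ and $D(\rho|_K)$ agree on each closed arc $X$ interior to $K$. By stacking we may assume $\rho$ split.

Cut $\rho$ at one point on each side of $X$, with supports in $K\setminus X$. Then $\rho\circ\beta\approx\rho_1\otimes\rho_2$, where $\rho_1$ lives on an arc between $X$ and $K$. Also $\rho|_K\circ\beta\approx\rho_1\otimes\rho_2|_K$. Since $\beta\otimes\bar\beta$ is trivial over $X$, both reflected states agree with $D(\rho_1)$ on $X$.
\end{proof}

\section{The obstruction in a Chern band}\label{sec:surf}

Let $\E=\ell^2(\ZZ^2;\CC^N)$, regarded as a real Hilbert space and placed in one horizontal layer. For a complex subspace $W\subset\E$, let $e_W$ be the \emph{empty} state, that is, the quasi-free state of $\A(W)$ with complex structure $i$. For an exponentially local projection $P$ on $\E$, let $\chi_P$ be the state in which the band $P$ is filled. Its complex structure is $i(1-2P)$.

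\begin{thm}\label{thm:surface}
Let $V$ be a system with time reversal which contains $\E$ as an on-site summand, with $t=i$ on $\E$. Let $P=P_0^{\oplus n}$, where $P_0$ is an exponentially local projection with odd Chern number, and put $W=P\E$. Suppose that $m$ is a $T$-invariant pure state of $\A(W^\perp)$ such that $e_W\otimes m$ is invertible. Then $8\mid n$.
\end{thm}

For $V=\E$ this is a statement about two dimensions. The map $T$ is then the particle-hole transformation of the band $W^\perp$. The theorem says that $n$ copies of a band with odd Chern number have no particle-hole symmetric invertible state unless $8\mid n$.

We first deduce the theorem from three propositions. Their proofs follow in Section~\ref{sec:tech}.

\subsection{The proof of Theorem~\ref{thm:surface}}

A \emph{symmetry} of a state $\phi$ is an automorphism $g$, induced by an on-site orthogonal involution, with $\phi\circ g=\phi$. Examples are $F$, and the flip $S$ of $\phi\otimes\phi$.

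\begin{prop}[defect invariants]\label{prop:inv}
To every invertible state $\phi$ with a symmetry $g$ one can assign $\ve(\phi,g)\in\ZZ_2$. If $\ve(\phi,g)=0$, one can assign a fourth root of unity $\kappa(\phi,g)$. If $\ve(\phi,F)=0$, one can assign a phase $\theta(\phi)$. They have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Under stacking $\ve$ adds. The invariants $\kappa$ and $\theta$ multiply whenever they are defined for both factors.
\item $\ve(\phi,\id)=0$ and $\kappa(\phi,\id)=1$. If $\phi$ is split, then $\ve(\phi,F)=0$ and $\theta(\phi)=1$.
\item $\theta(\phi)^2\,\kappa(\phi,F)=1$.
\item If two pairs have the same modes and the same involution over an open arc, and the states agree there, then their invariants coincide.
\item The invariants are unchanged by a planar evolution with $g$-invariant terms.
\end{enumerate}
\end{prop}

\begin{prop}[flip and parity]\label{prop:flip}
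Let $\phi$ be invertible, with $\ve(\phi,F)=\ve(\phi\otimes\phi,S)=0$. Then
\[
\kappa(\phi\otimes\phi,S)=\kappa(\phi,F).
\]
\end{prop}

\begin{prop}[Chern bands]\label{prop:chern}
If $P_0$ has odd Chern number, then $\ve(\chi_{P_0},F)=0$ and $\theta(\chi_{P_0})^4=-1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
If the hypothesis holds for an odd $n$, then stacking four copies shows that it holds for $4n$, which is even and not divisible by $8$. So it suffices to treat even $n$. Put
\[
\phi:=e_W\otimes m,\qquad\rho:=\tr_W\otimes\, m .
\]
The state $\rho$ is $T$-invariant.

\emph{Step 1: $\rho$ is regular.} Add a second copy of $\E$, in the state $\rho'=e_W\otimes\tr_{\E\ominus W}$. The rotation by $\pi/2$ between the two copies of $W$ has an exponentially local generator, so it defines a planar evolution. It takes $\rho\otimes\rho'$ to $\phi\otimes\tr_\E$. The latter state is regular, so $\rho$ is regular by Lemma~\ref{lem:planar}.

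\emph{Step 2: the invariants of $D(\rho)$ are trivial.} Let $K=[b,c)$ be an arc. By Lemmas~\ref{lem:restrict}, \ref{lem:D}(f) and~\ref{lem:Dlocal}, both $D(\rho)$ and $D(\rho|_K)$ are invertible and have the symmetry $S_T$. They agree on a small arc inside $K$. Outside $K$, the state $D(\rho|_K)$ has no modes, so there it agrees with the state of the empty system. Applying Proposition~\ref{prop:inv}(iv) twice gives
\begin{equation}\label{eq:Dtriv}
\ve(D(\rho),S_T)=\ve(D(\rho),F)=0,\qquad\kappa(D(\rho),S_T)=\theta(D(\rho))=1 .
\end{equation}

\emph{Step 3: comparison with $\phi\otimes\phi$.} Parametrize $V\oplus V$ by $(v,w)\mapsto(v,tw)$. This is an on-site change of basis, and it turns $S_T$ into the flip $S$. By Lemma~\ref{lem:D}, in the new coordinates
\[
D(\rho)=D(\tr_W)\otimes m\otimes m ,
\]
and $D(\tr_W)$ has complex structure $(v,w)\mapsto(-iw,-iv)$. This equals $-i$ on the flip-even subspace $W_+$ of $W\oplus W$, and $+i$ on the flip-odd subspace. The state $e_W\otimes e_W$ has complex structure $+i$ on both.

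Add a copy of $\E$ in the product state $e_\E$, with $S$ acting trivially on it. Rotate by $\pi/2$ between $W_+$ and the subspace $W$ of this copy. This is a planar evolution with $S$-invariant terms, and it takes $D(\rho)\otimes e_\E$ to $\phi\otimes\phi\otimes\chi_P$. Put $\theta_0:=\theta(\chi_{P_0})$, so that $\theta_0^4=-1$. Since $\ve(\phi\otimes\phi,F)=2\ve(\phi,F)=0$, Proposition~\ref{prop:inv} and \eqref{eq:Dtriv} give
\begin{equation}\label{eq:phiphi}
\ve(\phi\otimes\phi,S)=0,\qquad\kappa(\phi\otimes\phi,S)=1,\qquad\theta(\phi\otimes\phi)=\theta_0^{-n}.
\end{equation}

\emph{Step 4: $\ve(\phi,F)=0$.} If an invertible state $\eta$ has $\ve(\eta,F)=0$, then
\[
\theta(\eta\otimes\eta)^4=\theta(\eta)^8=\kappa(\eta,F)^{-4}=1 .
\]
Let $p$ be the ground state of a periodic $p+ip$ superconductor, with complex structure $\J_p$. Then $p\otimes p=\chi_{P_1}$, where $P_1=\frac12(1+i\J_p)$ has Chern number $\pm1$. By Proposition~\ref{prop:chern}, $\theta(p\otimes p)^4=-1$, so $\ve(p,F)=1$. Since $n$ is even, \eqref{eq:phiphi} shows that $\eta=\phi\otimes p$ also has $\theta(\eta\otimes\eta)^4=-1$. So $\ve(\phi\otimes p,F)=1$, and therefore $\ve(\phi,F)=0$.

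\emph{Step 5.} Proposition~\ref{prop:flip} now applies, and
\[
\theta_0^{-n}=\theta(\phi)^2=\kappa(\phi,F)^{-1}=\kappa(\phi\otimes\phi,S)^{-1}=1 .
\]
As $\theta_0$ is a primitive eighth root of unity, $8\mid n$.
\end{proof}

\subsection{Technical lemmas}\label{sec:tech}

Let $\sigma$ be an automorphism of a graded factor with $\sigma^2=\ad_u$. Then $\ad_{\sigma(u)}=\sigma\sigma^2\sigma^{-1}=\ad_u$. Hence
\[
\sigma(u)=\kappa(\sigma)\,u
\]
for a phase $\kappa(\sigma)$, which we call the \emph{obstruction} of $\sigma$.

\begin{lem}\label{lem:obs}
We have $\kappa(\sigma)^2=(-1)^{|u|}$, and $\kappa(\ad_w\sigma)=\kappa(\sigma)$ for every homogeneous unitary $w$. If $\sigma_1,\sigma_2$ commute, and each fixes the unitary $u_j$ of the other, then $\kappa(\sigma_1\sigma_2)=\kappa(\sigma_1)\kappa(\sigma_2)$.
\end{lem}
\begin{proof}
The first claim is the identity $\sigma^2(u)=\ad_u(u)=(-1)^{|u|}u$. The square of $\ad_w\sigma$ is implemented by $u'=w\sigma(w)u$, and
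\[
\sigma(u')=\kappa(\sigma)\,\sigma(w)\ad_u(w)\,u=(-1)^{|u||w|}\kappa(\sigma)\,\sigma(w)uw .
\]
Applying $\ad_w$ gives $\kappa(\sigma)u'$. For the last claim use $u=u_1u_2$.
\end{proof}

\begin{defn}[defect]
Let $\phi$ be invertible with a symmetry $g$, and let $X$ be a closed arc of length less than $\pi$. A \emph{$g$-defect with core $X$} is an automorphism of the form
\[
\sigma=\id_{\text{left of }X}\otimes\sigma_X\otimes g_{\text{right of }X}
\]
such that $\phi\circ\sigma$ agrees with $\phi$ on a neighborhood of $X$.
\end{defn}

The formula defines $\sigma$ on $\A_K$ for every arc $K$ with $X$ in its interior. By Lemma~\ref{lem:glue}, $\sigma$ extends to an automorphism of $M_K$. By Lemma~\ref{lem:impl}, $\sigma^2=\ad_u$ with $u$ localized arbitrarily near $X$.

Any two cores lie in a common arc. By Lemma~\ref{lem:impl} again, two $g$-defects differ there by $\ad_w$, with $w$ localized arbitrarily near the hull of the cores. So all $g$-defects of $\phi$ have the same obstruction.

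A defect need not exist, because it may bind a Majorana mode. Call a system \emph{full} if every open arc contains infinitely many modes.

\begin{lem}[existence of defects]\label{lem:exist}
Let $\phi$ be a split pure state of a full system, with a symmetry $g$. Then either there is no $g$-defect, or every open arc contains the core of one. Put $\ve(\phi,g)=1$ in the first case and $\ve(\phi,g)=0$ in the second. Then $\ve$ adds under stacking.
\end{lem}
\begin{proof}
Take half-open arcs $I_b,I_c$ with disjoint closures, and with interior points $b,c$. Let $I_1,I_2$ be the two complementary arcs. Let $\beta$ cut $\phi$ at the four endpoints, with small supports which avoid $b$ and $c$. Let $g_{[b,c)}$ act as $g$ on the sites over $[b,c)$, and trivially elsewhere. Put
\[
\phi_0=\phi\circ\beta,\qquad\phi_1=\phi\circ g_{[b,c)}\circ\beta .
\]

On $I_1$, and on $I_2$, these states coincide because $\phi\circ g=\phi$. They are of type I there. The state $\phi$ is quasi-equivalent to a product on disjoint closed neighborhoods of $I_b$ and $I_c$. The map $g_{[b,c)}\beta$ preserves the algebras of such neighborhoods. So $\phi_1$ is quasi-equivalent to a product on $I_b\cup I_c$. By (A2), the pure state $\phi_1$ is thus quasi-equivalent to a product over all four arcs, with pieces of type I.

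Let $\ve_b$ be the difference of the parities, in the sense of (A2), of $\phi_1|_{I_b}$ and $\phi_0|_{I_b}$. Define $\ve_c$ likewise. Both states have total parity zero, so $\ve_b=\ve_c$.

Suppose $\ve_b=0$. By (A3) there is $\delta$, supported in $I_b$, such that $\phi_1\circ\delta$ agrees with $\phi_0$ on $I_b$. The two then agree on $I_2\cup I_b\cup I_1$. So near $b$ the automorphism $g_{[b,c)}\beta\delta\beta^{-1}$ is a defect, with core slightly larger than $I_b$. In the same way $\ve_c=0$ gives an automorphism near $c$ which is $g$ on the left and trivial on the right. Composing it with $g$ gives a defect.

Conversely, suppose there is a defect whose core, together with $b$, lies in a subarc of $I_b$ missing the supports of $\beta$. Near $b$ it has the form $g_{[b,c)}\delta$, with $\delta$ supported in that subarc. Then $\phi_1\circ\delta$ agrees with $\phi_0$ on $I_b$, so $\ve_b=0$.

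Hence one defect produces a defect with small core in any arc outside its own core. Repeating this once gives a defect in every arc. Consequently $\ve_b=\ve(\phi,g)$ for all choices with short arcs. The number $\ve_b$ adds under stacking, by (A2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
\emph{The invariants $\ve$ and $\kappa$.} Choose an inverse $\phi'$ of $\phi$ on a full system, stacking with a product state if necessary. Put
\[
\ve(\phi,g):=\ve(\phi\otimes\phi',g\otimes\id).
\]
If this vanishes, let $\kappa(\phi,g)$ be the obstruction of any $(g\otimes\id)$-defect. Tensor products of defects are defects, so Lemmas~\ref{lem:obs} and~\ref{lem:exist} give the stacking laws. The identity is an $\id$-defect. If $\phi''$ is a second inverse, both choices give the values of $\phi\otimes\phi'\otimes\phi\otimes\phi''$ with $g$ acting on the first factor only. So the invariants are well defined.

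We also note the following.
\begin{itemize}[leftmargin=2em]
\item[$(*)$] If $\phi\otimes\eta$ has a $(g\otimes\id)$-defect for some invertible $\eta$, then $\ve(\phi,g)=0$, and $\kappa(\phi,g)$ is the obstruction of that defect.
\end{itemize}
Indeed, stacking $\eta$ with an inverse of $\eta$ and with $\phi'$ gives an inverse of $\phi$.

Now let $(\phi_1,g_1)$ and $(\phi_2,g_2)$ agree on an open arc, with $\ve(\phi_1,g_1)=0$. A defect of $\phi_1\otimes\phi_1'$ with core in that arc is also a defect of $\phi_2\otimes\phi_1'$, with the same obstruction. So $(*)$ proves (iv) for $\ve$ and $\kappa$.

\emph{The invariant $\theta$.} Suppose first that $\phi$ itself has $F$-defects in every arc. Let $\sigma,\tau$ be two of them, with the core of $\sigma$ to the left of that of $\tau$ and disjoint from it. They commute, because even automorphisms commute with $F$. Write $\sigma\tau^{-1}=\ad_U$. Then $\ad_{\sigma(U)}=\ad_U$, so there is a phase $\theta$ with
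\begin{equation}\label{eq:theta}
\sigma(U)=(-1)^{|U|}\,\theta\,U .
\end{equation}

Replace $\tau$ by another defect $\ad_w\tau$ to the right of the core of $\sigma$. Then $U$ becomes $Uw^*$, and $\sigma(w)=(-1)^{|w|}w$. So $\theta$ is unchanged.

Next replace $\sigma$ by another defect $\sigma'=\ad_w\sigma$ to the left of the core of $\tau$. Then $U$ becomes $wU$. Here $\tau(w)=w$, so $\sigma(w)=\ad_U(w)$. Therefore
\[
\sigma'(wU)=(-1)^{|w|(|w|+|U|)}\,w\ad_U(w)\,\sigma(U)\,w^*=(-1)^{|w|+|U|}\,\theta\,wU ,
\]
and $\theta$ is unchanged again. Moves of these two kinds connect all pairs of defects. So $\theta$ depends only on $\phi$, and it can be computed in any open arc. It multiplies under stacking, as one sees by taking $U=U_1\otimes U_2$.

Write $\sigma^2=\ad_u$ and $\kappa=\kappa(\sigma)$. Since $\tau(u)=u$, we have $\ad_U(u)=\kappa u$, and hence $\ad_u(U)=\kappa^{-1}U$. But $\sigma^2(U)=\theta^2U$ by \eqref{eq:theta}. Thus $\theta^2\kappa=1$.

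If $\phi$ is split, let $\beta$ cut it at $b$ and $c$. The automorphism $\beta F_{[b,c)}\beta^{-1}$ preserves the equivalence class of $\phi$. It equals $\sigma\tau^{-1}$ for defects $\sigma$ at $b$ and $\tau$ at $c$. By (A2), $U$ lies in the weak closure of $\beta(\A_{[b,c)})$, on which $\sigma$ acts as $F$. So $\theta=1$.

Finally, let $\phi$ be any invertible state with $\ve(\phi,F)=0$. Consider $\phi\otimes\phi'\otimes\phi$. The first two factors have $(F\otimes\id)$-defects in every arc. The last two form a split state, so they have $F$-defects in every arc. The composites are $F$-defects of the whole stack.

We may therefore define $\theta(\phi):=\theta(\phi\otimes\eta)$, where $\eta$ is any split pure state such that $\phi\otimes\eta$ has $F$-defects in every arc. This does not depend on $\eta$, because $\theta$ is multiplicative and equals $1$ on split states. Properties (i)--(iii) follow. For (iv), stack both states with $\eta_1\otimes\eta_2$ and compute in the common arc.

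\emph{Property \textup{(v)}.} The state $\phi\circ\beta'$ of Lemma~\ref{lem:planar}(b) is invertible and $g$-invariant. Apply (iv) twice.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flip}]
The idea is to reflect twice. The result is a twisted sector of $\phi\otimes\phi$ which carries an antiunitary involution, and this forces its obstruction to be trivial.

\emph{Step 1: the double reflection.} Take arcs $K=[b,c)\subset K'=[b',c)$ with $b'\ne b$, and put
\[
\Delta:=D(\phi|_K),\qquad\eta:=D(\phi|_{K'})[1,2],\qquad\hat\eta:=D(\eta|_K).
\]
In $\hat\eta$, the reflected partners of copies $1$ and $2$ are numbered $3$ and $4$. All of these states are invertible, by Lemmas~\ref{lem:restrict} and~\ref{lem:Dlocal}. We now use Lemmas~\ref{lem:D} and~\ref{lem:Dlocal} repeatedly.

Near $b$, and near each interior point of $K$, the state $\eta$ agrees with $D(\phi)=\phi\otimes\bar\phi$. So $\eta|_K$ agrees there with $\phi|_K\otimes\bar\phi|_K$. Hence, near these points,
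\begin{equation}\label{eq:nearb}
\hat\eta\approx D(\phi|_K)[1,3]\otimes D(\bar\phi|_K)[2,4]=\Delta[1,3]\otimes\Delta[-4,2].
\end{equation}
Near $c$, the state $\eta|_K$ agrees with the pure state $\eta$, which agrees with $\Delta$. Hence, near $c$,
\begin{equation}\label{eq:nearc}
\hat\eta\approx\eta[1,2]\otimes\bar\eta[3,4]\approx\Delta[1,2]\otimes\Delta[4,3].
\end{equation}

Let $\phi'$ be an inverse of $\phi\otimes\phi$ on a full system. Put $\varphi:=\phi[1]\otimes\phi[4]\otimes\phi'$, and
\[
\zeta:=D(\varphi|_K)=\Delta[1,3]\otimes\Delta[4,2]\otimes D(\phi'|_K),\qquad
\zeta':=\hat\eta\otimes D(\phi'|_K).
\]
These are invertible states of one algebra. Both are reflected states, and their antilinear swaps are the same map: it exchanges $1\leftrightarrow3$, $2\leftrightarrow4$, and the ancilla with its partner.

Let $F_4$ be the parity of copy $4$, and let $S$ be the flip of copies $1$ and $4$. Both are symmetries of $\varphi$. By \eqref{eq:nearb} and \eqref{eq:nearc}, the state $\zeta'$ agrees with
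\begin{itemize}[leftmargin=2em]
\item $\zeta\circ(F_4\otimes\id)$ near $b$;
\item $\zeta\circ(S\otimes\id)$ near $c$;
\item $\varphi\otimes\bar\varphi$ near interior points of $K$, as does $\zeta$.
\end{itemize}

\emph{Step 2: the twisted sector.} By hypothesis, $\varphi$ has an $F_4$-defect $\sigma_0$ and an $S$-defect $\sigma_S$. Choose their cores disjoint and interior to $K$, with that of $\sigma_0$ on the left. The automorphism $\sigma_F:=F_4\sigma_0^{-1}$ is $F_4$ to the left of its core and trivial to the right. Its square is inner by Lemma~\ref{lem:impl}.

If $\sigma_1$ is an $F_4$-defect further to the right, then $\sigma_F\sigma_1$ is an inner perturbation of the involution $F_4$. So Lemma~\ref{lem:obs} gives $\kappa(\sigma_F)=\kappa(\phi,F)^{-1}$. By the same lemma, the automorphism $\sigma:=\sigma_F\sigma_S$ of the algebra $M=M_K$ of $\varphi$ has obstruction
\begin{equation}\label{eq:ksigma}
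\kappa(\sigma)=\kappa(\phi,F)^{-1}\,\kappa(\phi\otimes\phi,S).
\end{equation}

This $\sigma$ equals $F_4$ near $b$ and $S$ near $c$, and it preserves the class of $\varphi$ on the interior of $K$. By Step 1 and Lemma~\ref{lem:glue}, $\zeta\circ(\sigma\otimes\id)$ agrees with $\zeta'$ near every point. By Lemma~\ref{lem:glue} again, these two pure states are equivalent.

In the representation of $\zeta'$, an even antiunitary with square $1$ implements the antilinear swap. The same therefore holds in the irreducible representation
\[
a\otimes1\mapsto\sigma(a),\qquad1\otimes\bar a\mapsto\Theta a\Theta\qquad\text{on }L^2(M).
\]

\emph{Step 3: the square of the antiunitary.} Write $\sigma^2=\ad_u$ with $u\in M$. Let $U_\sigma$ be the canonical implementer of $\sigma$, which commutes with $J$, $\Gamma$ and $\Theta$. The unitary $u\Gamma^{|u|}$ implements $\sigma^2$ on $M$ and commutes with $\Theta M\Theta$. Hence the antiunitary
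\[
C:=u\,\Gamma^{|u|}\,U_\sigma^{-1}\,\Theta
\]
satisfies $C\sigma(a)C^{-1}=\Theta a\Theta$ and $C\,\Theta a\Theta\,C^{-1}=\sigma(a)$. That is, $C$ implements the antilinear swap.

By irreducibility, $C$ is a phase times the antiunitary of Step 2. So $C$ is even and $C^2=1$. In particular $u$ is even, so that $\Theta u\Theta=JuJ$ and $U_\sigma^2=uJuJ$. Therefore
\[
1=C^2=u\,J\sigma^{-1}(u)J\,U_\sigma^{-2}=\kappa(\sigma)\,uJuJ\,U_\sigma^{-2}=\kappa(\sigma).
\]
Together with \eqref{eq:ksigma}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chern}]
This is Laughlin's flux argument. Write $P=P_0$. The state $\chi_P$ is invertible by Example~\ref{ex:free}. For $X\subset\bS^1$, let $\Lambda_X$ project onto the sites over $X$. Put $\Lambda=\Lambda_{[b,c)}$, and let $X_b,X_c$ be short disjoint closed arcs with $b,c$ in their interiors. Define
\[
k:=-P\Lambda P^\perp-P^\perp\Lambda P,\qquad h:=\Lambda+\Lambda_{X_b}k\Lambda_{X_b}+\Lambda_{X_c}k\Lambda_{X_c}.
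\]
The operator $\Lambda+k$ commutes with $P$. The matrix elements $k_{xy}$ decay exponentially in $\|x-y\|$, and in the distance from $x$ to the two rays. So $h-(\Lambda+k)$ is trace class, and hence so is $[e^{i\pi h},P]$.

By (A4), the automorphism induced by $e^{i\pi h}$ preserves the class of $\chi_P$. Outside $X_b\cup X_c$ it acts as $F$ over $[b,c)$ and trivially elsewhere. Near $b$ it is thus an $F$-defect $\sigma$ with core $X_b$. By $(*)$, $\ve(\chi_P,F)=0$.

The square $\sigma^2=\ad_u$ is induced by the unitary $y_0$ which equals $e^{2\pi ih}$ over $X_b$ and $1$ elsewhere. By (A4), $|u|\equiv\ind(Py_0P)\pmod2$.

To compute this index, choose a continuous real function $\lambda$ on $\bS^1$ which equals the indicator of $[b,c)$ outside the interiors of $X_b$ and $X_c$. Choose also a continuous $f$ with $f=1$ on $X_b$ and $f=0$ on $X_c$. Regard both as multiplication operators, and put
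\[
y_s:=1+f\bigl(e^{2\pi i((1-s)h+s\lambda)}-1\bigr),\qquad s\in[0,1].
\]
This is a norm-continuous path of unitaries starting at $y_0$. Continuous functions of the direction commute with $P$ modulo compact operators, since $P$ is spherically-local \cite{CS26}. So does $h$, and hence so does each $y_s$.

The endpoint $y_1$ is a continuous function of the direction with winding number one. So $\ind(Py_0P)=\ind(Py_1P)$ is the Chern number of $P$, up to sign. Thus $u$ is odd. Lemma~\ref{lem:obs} gives $\kappa(\chi_P,F)^2=-1$, and Proposition~\ref{prop:inv}(iii) gives $\theta(\chi_P)^4=-1$.
\end{proof}

\section{The three-dimensional symmetry classes}\label{sec:3d}

We first reduce all free Hamiltonians to one model. Let $\mathcal U=\ell^\infty(\ZZ^3;\RR)\rtimes\ZZ^3$ be the real uniform Roe algebra. Gapped class DIII Hamiltonians over $\mathcal U$, up to homotopy and stacking with on-site Hamiltonians, form the group $KO_3(\mathcal U)$ \cite{Kub17,Kel17}. The index $\nu$ is a homomorphism on this group.

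\begin{lem}\label{lem:free}
The homomorphism $\nu$ is injective, and the phase of $\psi_H$ depends only on $\nu(H)$.
\end{lem}
\begin{proof}
The spectral sequence of a crossed product \cite[\S6]{Kas88} reads
\[
E^2_{pq}=H_p\bigl(\ZZ^3;\ell^\infty(\ZZ^3;KO_q(\RR))\bigr)\ \Longrightarrow\ KO_{p+q}(\mathcal U).
\]
Consider total degree $3$. The group $KO_3(\RR)$ vanishes. For $q=1,2$ the coefficients are all functions $\ZZ^3\to\ZZ_2$. This module is coinduced, so by Poincar\'e duality its homology vanishes for $p\ne3$. The remaining term $E^2_{3,0}$ consists of the invariant integer functions, and equals $\ZZ$. So $KO_3(\mathcal U)$ is a subgroup of $\ZZ$. Since $\nu$ is not zero, it is injective.

Thus two Hamiltonians with equal index are joined, after stacking with on-site ones, by a norm-continuous gapped symmetric path. Approximate it by a piecewise linear path with symmetric finite-range intermediate vertices. The Combes--Thomas estimate shows that $\J_s$ and $\dot\J_s$ are then uniformly exponentially local. Example~\ref{ex:free} gives a symmetric evolution.
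\end{proof}

Here is the model. Let $P=P_1^{\oplus n}$ act on $\E$, where $P_1$ is periodic and exponentially local, with Chern number $\pm1$. Place two copies $\E^a_z,\E^b_z$ of $\E$ in each layer $x_3=z$. Put $t=i$ on $\E^a_z$ and $t=-i$ on $\E^b_z$. Pair
\[
P^\perp\E^a_z\ \text{ with }\ P^\perp\E^b_z,\qquad\qquad P\E^a_{z+1}\ \text{ with }\ P\E^b_z .
\]
On each pair let $\J v^a=v^b$ and $\J v^b=-v^a$. Then $\J$ is exponentially local and anticommutes with $t$. So $H_n:=i\J$ is of class DIII.

The map from the $a$ modes to the $b$ modes has symbol $P^\perp+e^{\pm ik_3}P$, whose winding number is $\pm n$. After complexification, the chiral block of $H_n$ is the direct sum of this unitary and its transpose. In three dimensions these have the same winding number. Hence
\begin{equation}\label{eq:2n}
\nu(H_n)=\pm2n .
\end{equation}

\begin{prop}\label{prop:model}
If $\psi_{H_n}$ is in the phase of a product state, then $8\mid n$.
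\end{prop}
\begin{proof}
Let $\psi$ be $\psi_{H_n}$ stacked with the product ancillas, so that $\psi\circ\alpha=\omega$ for a symmetric evolution $\alpha$ and a product state $\omega$. Put $W=P\E^a_1$ and $W'=P\E^b_0$. These are the only modes paired across the plane $x_3=\frac12$. So
\[
\psi=\psi_-\otimes\psi_{WW'}\otimes\psi_+ .
\]
Here $\psi_+$ lives on the modes with $x_3\ge1$ orthogonal to $W$, and $\psi_-$ on the modes with $x_3\le0$ orthogonal to $W'$. Both are pure and $T$-invariant.

Let $\alpha_+$ be generated by the terms of $\alpha$ supported in $x_3\ge2$, and $\alpha_-$ by those supported in $x_3\le-1$. Then $m:=\psi_+\circ\alpha_+$ is pure and $T$-invariant. We show that $e_W\otimes m$ is invertible.

On $W\oplus W'$ the complex structures $\J$ and $t=i\oplus(-i)$ anticommute. By Example~\ref{ex:free}, a planar evolution $R$ acting on $W\oplus W'$ takes $\psi_{WW'}$ to $e_W\otimes\bar e_{W'}$. It commutes with $\alpha_\pm$. By (A1), the evolution $\beta:=\alpha^{-1}\alpha_+\alpha_-$ is planar. Hence
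\[
(e_W\otimes m)\otimes\bigl(\bar e_{W'}\otimes(\psi_-\circ\alpha_-)\bigr)=\psi\circ\alpha_+\alpha_-\circ R=\omega\circ\beta\circ R .
\]
The right side is split, by Lemma~\ref{lem:planar}. So $e_W\otimes m$ is an invertible state of the upper half-space, and Theorem~\ref{thm:surface} gives $8\mid n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:free}, the assignment $\nu(H)\mapsto[\psi_H]$ is a well-defined homomorphism from the group of free indices to the monoid of phases. Its kernel is a subgroup of $\ZZ$. If $\psi_H\sim\psi_{H'}$, the kernel contains $\nu(H)-\nu(H')$.

Suppose this number is not divisible by $16$. Then some positive multiple of its absolute value is congruent to $8$ modulo $16$. So the kernel contains $\pm2n$ for some positive $n\equiv4\pmod8$. By \eqref{eq:2n}, $\psi_{H_n}$ is then in the phase of a product state. This contradicts Proposition~\ref{prop:model}.
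\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In class AIII, the many-body symmetry consists of charge conservation and an antilinear particle-hole transformation. Composing the latter with a charge rotation by $\pi/2$ gives a time reversal $T$ with $T^2=F$. As in \eqref{eq:2n}, a Hamiltonian with winding number $n$ has $\nu=\pm2n$, with a fixed sign.

Class CI reduces to class AIII on keeping only the spin rotations about one axis. Its generator has winding number two \cite{SRFL08}, so index $n$ gives $\nu=\pm4n$.

An equivalence in either class is in particular an equivalence in the sense of Definition~\ref{def:phase}. So Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{Standard facts}\label{app}

\noindent\textbf{(A1) Comparison of evolutions.} Evolutions form a group. Let $\alpha,\alpha'$ be generated by $\Phi,\Phi'$. If $\Phi-\Phi'$ is concentrated near $Y$, then $\alpha'^{-1}\alpha$ is generated by an interaction concentrated near $Y$. If $\sum_Z\sup_s\|\Phi_Z(s)-\Phi'_Z(s)\|<\infty$, then $\alpha'^{-1}\alpha=\ad_u$ for an even unitary $u\in\A$. Both statements follow from the interaction picture and the Lieb--Robinson bound. See \cite[Section 2]{So21}, and \cite{NSY18} for the fermionic bound.

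\medskip\noindent\textbf{(A2) Graded factors of type I.} Such an algebra is either $B(\mathcal H)$ with an inner grading, which we call \emph{parity} $0$, or its tensor product with one odd generator, which we call \emph{parity} $1$; see for example \cite{BO21}. Parities add under tensor products. If a tensor product of graded factors is of type I, then so is each factor. A graded von Neumann algebra containing a graded type I factor $N$ is the tensor product of $N$ and its graded relative commutant, as one sees with homogeneous matrix units. In particular, if $\rho|_X$ is of type I, then $\rho\approx\rho|_X\otimes\rho|_{X^c}$.

\medskip\noindent\textbf{(A3) Homogeneity.} Let $V$ be separable and infinite-dimensional. If $\eta,\eta'$ are primary even states of $\A(V)$, of type I and of equal parity, then $\eta\circ\delta\approx\eta'$ for an even automorphism $\delta$.

In parity $0$ the states are quasi-equivalent to pure even states. The Jordan--Wigner transformation makes them $\ZZ_2$-invariant pure states of a half-infinite spin chain. By the main theorem of \cite{Og21}, two such states are related, up to quasi-equivalence, by a symmetric automorphism when their classes in $H^2(\ZZ_2;U(1))$ agree. This group is zero. Parity $1$ reduces to parity $0$ by splitting off one generator with (A2).

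\medskip\noindent\textbf{(A4) Bogoliubov automorphisms.} A complex-linear unitary $y$ on $\E$ induces an automorphism which is unitarily implemented in the GNS representation of $\chi_P$ if and only if $[y,P]$ is Hilbert--Schmidt. The implementer is then homogeneous, and its degree is the Fredholm index of $PyP$ on $P\E$, modulo $2$ \cite{CHO82,Ara87}.

\begin{thebibliography}{MFCV14}
\bibitem[ABD+24]{ABD24} A. Altland, P. W. Brouwer, J. Dieplinger, M. S. Foster, M. Moreno-Gonzalez, L. Trifunovic: Fragility of surface states in non-Wigner-Dyson topological insulators. Phys. Rev. X \textbf{14}, 011057 (2024).
\bibitem[Ara87]{Ara87} H. Araki: Bogoliubov automorphisms and Fock representations of canonical anticommutation relations. Contemp. Math. \textbf{62}, 23--141 (1987).
\bibitem[BBR24]{BBR24} S. Bachmann, A. Bols, M. Rahnama: Many-body Fu--Kane--Mele index. Preprint (2024).
\bibitem[BDH15]{BDH15} A. Bartels, C. L. Douglas, A. Henriques: Conformal nets I: coordinate-free nets. Int. Math. Res. Not. (2015).
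\bibitem[BMNS12]{BMNS12} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims: Automorphic equivalence within gapped phases of quantum lattice systems. Commun. Math. Phys. \textbf{309}, 835--871 (2012).
\bibitem[BO21]{BO21} C. Bourne, Y. Ogata: The classification of symmetry protected topological phases of one-dimensional fermion systems. Forum Math. Sigma \textbf{9}, e25 (2021).
\bibitem[CHO82]{CHO82} A. L. Carey, C. A. Hurst, D. M. O'Brien: Automorphisms of the canonical anticommutation relations and index theory. J. Funct. Anal. \textbf{48}, 360--393 (1982).
\bibitem[Con77]{Con77} A. Connes: Periodic automorphisms of the hyperfinite factor of type II$_1$. Acta Sci. Math. (Szeged) \textbf{39}, 39--66 (1977).
\bibitem[COSY20]{COSY20} C. C\'ordova, K. Ohmori, S.-H. Shao, F. Yan: Decorated $\ZZ_2$ symmetry defects and their time-reversal anomalies. Phys. Rev. D \textbf{102}, 045019 (2020).
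\bibitem[CS26]{CS26} J.-H. Chung, J. Shapiro: Topological classification of insulators: III. Non-interacting spectrally-gapped systems in all dimensions. arXiv:2602.12512 (2026).
\bibitem[DKS26]{DKS26} A. Debray, C. Krulewski, L. Stehouwer: Unraveling the Bott spiral. arXiv:2605.00316 (2026).
\bibitem[EN14]{EN14} D. V. Else, C. Nayak: Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge. Phys. Rev. B \textbf{90}, 235137 (2014).
\bibitem[FCV13]{FCV13} L. Fidkowski, X. Chen, A. Vishwanath: Non-Abelian topological order on the surface of a 3D topological superconductor from an exactly solved model. Phys. Rev. X \textbf{3}, 041016 (2013).
\bibitem[FH21]{FH21} D. S. Freed, M. J. Hopkins: Reflection positivity and invertible topological phases. Geom. Topol. \textbf{25}, 1165--1330 (2021).
\bibitem[FK10]{FK10} L. Fidkowski, A. Kitaev: Effects of interactions on the topological classification of free fermion systems. Phys. Rev. B \textbf{81}, 134509 (2010).
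\bibitem[Haa75]{Haa75} U. Haagerup: The standard form of von Neumann algebras. Math. Scand. \textbf{37}, 271--283 (1975).
\bibitem[HKT20]{HKT20} I. Hason, Z. Komargodski, R. Thorngren: Anomaly matching in the symmetry broken phase: domain walls, CPT, and the Smith isomorphism. SciPost Phys. \textbf{8}, 062 (2020).
\bibitem[JST26]{JST26} C. Jones, N. Sopenko, R. Thorngren: Quantum cellular automata and invertible phases of matter. arXiv:2608.26456 (2026).
\bibitem[Kas88]{Kas88} G. G. Kasparov: Equivariant $KK$-theory and the Novikov conjecture. Invent. Math. \textbf{91}, 147--201 (1988).
\bibitem[Kel17]{Kel17} J. Kellendonk: On the $C^*$-algebraic approach to topological phases for insulators. Ann. Henri Poincar\'e \textbf{18}, 2251--2300 (2017).
\bibitem[Kit06]{Kit06} A. Kitaev: Anyons in an exactly solved model and beyond. Ann. Phys. \textbf{321}, 2--111 (2006).
\bibitem[Kit09]{Kit09} A. Kitaev: Periodic table for topological insulators and superconductors. AIP Conf. Proc. \textbf{1134}, 22--30 (2009).
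\bibitem[Kit15]{Kit15} A. Kitaev: Homotopy-theoretic approach to SPT phases in action: $\ZZ_{16}$ classification of three-dimensional superconductors. Lecture at IPAM (2015).
\bibitem[KTTW15]{KTTW15} A. Kapustin, R. Thorngren, A. Turzillo, Z. Wang: Fermionic symmetry protected topological phases and cobordisms. J. High Energy Phys. \textbf{12}, 052 (2015).
\bibitem[Kub17]{Kub17} Y. Kubota: Controlled topological phases and bulk-edge correspondence. Commun. Math. Phys. \textbf{349}, 493--525 (2017).
\bibitem[Kub25]{Kub25} Y. Kubota: Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum. Preprint (2025).
\bibitem[MFCV14]{MFCV14} M. A. Metlitski, L. Fidkowski, X. Chen, A. Vishwanath: Interaction effects on 3D topological superconductors: surface topological order from vortex condensation, the 16 fold way and fermionic Kramers doublets. arXiv:1406.3032 (2014).
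\bibitem[MS26]{MS26} A. Mazhar, J. Shapiro: The $\ZZ_2$-index of a pair of pure states and the topology of interacting 1D superconductors. arXiv:2608.28796 (2026).
\bibitem[NO22]{NO22} P. Naaijkens, Y. Ogata: The split and approximate split property in 2D systems: stability and absence of superselection sectors. Commun. Math. Phys. \textbf{392}, 921--950 (2022).
\bibitem[NSY18]{NSY18} B. Nachtergaele, R. Sims, A. Young: Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems. Contemp. Math. \textbf{717}, 93--115 (2018).
\bibitem[Oga21]{Og21} Y. Ogata: A classification of pure states on quantum spin chains satisfying the split property with on-site finite group symmetries. Trans. Amer. Math. Soc. Ser. B \textbf{8}, 39--65 (2021).
\bibitem[Oga22]{Og22} Y. Ogata: An invariant of symmetry protected topological phases with on-site finite group symmetry for two-dimensional fermion systems. Commun. Math. Phys. \textbf{395}, 405--457 (2022).
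\bibitem[PS16]{PSB16} E. Prodan, H. Schulz-Baldes: Bulk and Boundary Invariants for Complex Topological Insulators. Springer (2016).
\bibitem[SHFH17]{SHFH17} H. Song, S.-J. Huang, L. Fu, M. Hermele: Topological phases protected by point group symmetry. Phys. Rev. X \textbf{7}, 011020 (2017).
\bibitem[Sop21]{So21} N. Sopenko: An index for two-dimensional SPT states. J. Math. Phys. \textbf{62}, 111901 (2021).
\bibitem[Sop24]{So24} N. Sopenko: An index for invertible phases of two-dimensional many-body quantum systems. Preprint (2024).
\bibitem[Sop25]{So25} N. Sopenko: Reflection positivity and a refined index for 2d invertible phases. Preprint (2025).
\bibitem[SRFL08]{SRFL08} A. P. Schnyder, S. Ryu, A. Furusaki, A. W. W. Ludwig: Classification of topological insulators and superconductors in three spatial dimensions. Phys. Rev. B \textbf{78}, 195125 (2008).
\bibitem[Wit16]{Wit16} E. Witten: Fermion path integrals and topological phases. Rev. Mod. Phys. \textbf{88}, 035001 (2016).
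\bibitem[WS14]{WS14} C. Wang, T. Senthil: Interacting fermionic topological insulators/superconductors in three dimensions. Phys. Rev. B \textbf{89}, 195124 (2014).
\bibitem[WS16]{WS16} C. Wang, T. Senthil: Half-filled Landau level, topological insulator surfaces, and three-dimensional quantum spin liquids. Phys. Rev. B \textbf{93}, 085110 (2016).
\end{thebibliography}

\end{document}
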